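\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\times}
\newcommand{\w}{\wedge}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bk}{\hfill $\Box$\medskip}

\title[Contact forms on products]
{\bf A direct construction of contact forms on products with strong
symplectic folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that $X\x M$ is contact whenever $X$ is a
closed contact manifold and $M$ has a strong symplectic fold of
convex type. Two classical h-principles and a sawtooth function give
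a contact form with finitely many jumps, and each jump is removed by
an explicit Lutz twist. No open book decomposition of $X$, heat flow
or overtwisted disk is needed.

\bigskip
\noindent {\bf Keywords}: contact form, symplectic fold, Lutz twist

\noindent {\bf AMS classification (2020)}: 53D10, 53D35, 57R17.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

This paper concerns the main theorem of Hajduk and Walczak
\cite[Theorem 3.1]{HW}: the product of a closed contact manifold $X$
and a manifold $M$ with a strong symplectic fold of convex type
carries a contact form. For $X=S^1$ this is due to Geiges and
Stipsicz \cite{GS}. Bourgeois \cite{Bo} treated surfaces $M$ of
positive genus, and Bowden, Crowley and Stipsicz \cite{BCS} treated
$M=S^2$.

The argument of \cite{HW} builds a confoliation from a Giroux--Mohsen
open book of $X$ \cite{Gi} and applies the heat flow of Altschuler
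and Wu \cite{AW}. One would like to replace the heat flow by an
explicit small perturbation, but this is impossible. As we explain in
Section \ref{finalsec}, the confoliation does not satisfy the
hypothesis of \cite{AW}, and already in dimension five no contact
form is $C^1$-close to it. The theorem is true nevertheless, because
$X\x M$ is almost contact and the existence theorem of Borman,
Eliashberg and Murphy \cite{BEM} applies. This is the only complete
proof known to us. It starts from Gromov's h-principle, converts the
remaining holes to Hamiltonian models, reduces these to one universal
model by a disorder lemma and equivariant coverings, and fills that
model with the help of an overtwisted disk.

Our proof does not use \cite{BEM}. Its only non-elementary inputs are
holonomic approximation and convex integration, as found in the
textbook \cite{EM}. They give a 1-form which may fail to be contact,
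but only in one pair of directions. We add a sawtooth term, formula
(\ref{saw}), and the form becomes contact except for finitely many
disjoint jumps. Each jump lies in a hypersurface $D^{2q-2}\x T^2$,
where $2q+1=\dim (X\x M)$. At the jump the form turns backwards in a
plane of 1-forms on $T^2$, and we let it go forwards around the
circle instead. Formula (\ref{final}) disposes of the extra turn near
$\p D^{2q-2}$. This works in an arbitrarily thin neighborhood of a
jump of any height, which is why no universal model is needed.

Several ingredients are borrowed. The use of convex integration
follows McDuff's treatment of even contact structures \cite{McD}, and
the jumps play the part of the saucers of \cite{BEM}. The extra turn
is the Lutz twist. The closest earlier construction is that of Etnyre
and Pancholi \cite{EP}. They proposed to cut off a Lutz twist in
higher dimensions by a double cover branched along a contact
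submanifold of Lutz--Bourgeois type \cite{Lu,Bo}, and we follow this
plan. Their construction of the branch locus was faulty; see the
erratum to \cite{EP}, which, as we recall it, repairs the step in
dimension five and appeals to \cite{BEM} in general. What we add is
an explicit branch locus in every dimension (Lemma \ref{bour}), and
the observation that a twist along a torus passing through a jump
removes that jump (Lemmas \ref{torus} and \ref{twist}).

\section{Preliminaries}\label{prel}

Pullbacks by projections are not indicated in the notation. We begin
with the structure introduced in \cite{HW}.

\begin{definition}
A strong symplectic fold of convex type on a compact manifold $M$
consists of a splitting $M=W_-\cup_NW_+$ along a closed hypersurface
$N\subset\Int M$, a contact form $\lambda$ on $N$, and 1-forms
$\gamma_\pm$ on $W_\pm$ with $d\gamma_\pm$ symplectic. In a tubular
neighborhood $N\x[-1,1]$ one requires $\gamma_-=e^t\lambda$ for
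$t\le0$ and $\gamma_+=e^{-t}\lambda$ for $t\ge0$.
\end{definition}

In \cite{HW} there is a further condition along $\p M$, which we
shall not need. An {\it almost contact structure} on a
$(2q+1)$-manifold is a pair $(\eta,\omega)$ of a 1-form and a 2-form
such that $\eta\w\omega^q$ vanishes nowhere. The functions used in
\cite{GS} provide one on our product.

\begin{lemma}\label{almost}
If $(X^{2m+1},\alpha)$ is contact and $M^{2n}$ has a strong
symplectic fold of convex type, then $X\x M$ is almost contact.
\end{lemma}

{\bf Proof.} Take $f:[-1,1]\to(0,\infty)$ equal to $e^{-|t|}$ near
$\pm1$, with $tf'(t)<0$ for $t\ne0$. Take $g$ odd and non-increasing,
equal to $\mp1$ near $\pm1$, with $g'(0)<0$. Then $f'g-fg'>0$. Extend
$g$ to $M$ by constants, and extend $f\lambda$ by $\gamma_\pm$ to a
form $\beta$ on $M$. For $\eta=g\alpha+\beta$ and
$\omega=d\alpha+dg\w\alpha+d\beta$ we have
$$\eta\w\omega^{m+n}=\binom{m+n}{m}\alpha\w(d\alpha)^m\w
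\bigl(g(d\beta)^n+n\,\beta\w dg\w(d\beta)^{n-1}\bigr).$$
The last factor equals
$nf^{n-1}(f'g-fg')\,dt\w\lambda\w(d\lambda)^{n-1}$ on $N\x[-1,1]$ and
$\mp(d\gamma_\pm)^n$ elsewhere. \bk

On $\C^{q-1}$ put $\theta=\im\sum\bar w_j\,dw_j$, and let $\kappa$ be
the contact form which $\theta$ induces on the unit sphere
$S^{2q-3}$. Let $T$ be a 2-torus with closed 1-forms $\mu_0,\mu_1$
such that $\mu_0\w\mu_1$ vanishes nowhere. For a complex number or
function $c$ we write
$$\mu(c)=(\re c)\,\mu_0+(\im c)\,\mu_1.$$
Call $c\in\C$ {\it rational} if the periods of $\mu(c)$ lie in
$2\pi\mathbb Q$. The classes of $\mu_0,\mu_1$ are a basis of
$H^1(T;\R)$, so rational points are dense. For $c=0$ the next lemma
is an instance of the construction in \cite{Lu,Bo}.

\begin{lemma}\label{bour}
If $q\ge2$ and $c$ is rational, then there is a function
$\varphi:S^{2q-3}\x T\to\C$ such that $\kappa+\mu(c+\eps\varphi)$ is
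contact for every $\eps>0$.
\end{lemma}

{\bf Proof.} Write $\mu(c)=d\psi$ with $\psi$ multivalued, and choose
an integer $k\ge1$ for which $e^{ik\psi}$ is single-valued. Put
$$p(w)=w_1^k+\dots+w_{q-1}^k,\qquad \varphi=e^{ik\psi}p(w).$$
The local change of variables $w\mapsto e^{i\psi}w$ pulls $\kappa$
back to $\kappa+\mu(c)$ and $p$ back to $\varphi$. Hence it suffices
to consider $\beta=\kappa+\eps\mu(p)$. With $p=p_0+ip_1$, the form
$\beta\w(d\beta)^{q-1}$ is the product of
$-(q-1)\eps^2\mu_0\w\mu_1$ and
$$(p_0\,dp_1-p_1\,dp_0)\w(d\kappa)^{q-2}
+(q-2)\,\kappa\w dp_0\w dp_1\w(d\kappa)^{q-3}.$$
The Reeb field of $\kappa$ is $iw$, we have $dp(iw)=ikp$, and $dp$ is
complex linear on $\xi=\ker\kappa$. So the last expression equals
$$\bigl(k|p|^2+\tfrac12\|dp|_\xi\|^2\bigr)\,\kappa\w(d\kappa)^{q-2}.$$
At a zero $w$ of $p$ on the sphere, $dp$ is non-zero on
$\C^{q-1}=\C w\oplus\xi$ and vanishes on $\C w$. Thus the coefficient
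is positive everywhere. \bk

We shall use the following standard facts about a 1-form $\beta$ on a
$2q$-manifold with $\beta\w(d\beta)^{q-1}$ nowhere zero. The kernel
of $d\beta$ on $\ker\beta$ is a line field, whose integral curves are
called {\it characteristics}. Flows along them preserve $\ker\beta$,
and a hypersurface is transverse to them exactly when $\beta$ is
contact on it. Therefore, if Darboux coordinates
$(w,z)\in\C^{q-1}\x\R$ on such a hypersurface are extended so as to
be constant on characteristics, then
\begin{equation}\label{pfaff}
\beta=G\,(\theta+dz)\quad\text{for some function }G>0.
\end{equation}

Finally we state the two h-principles, in the special case of
1-forms. Both go back to Gromov \cite{Gr}. The first is holonomic
approximation. The second is convex integration for open ample
relations, in its relative version; the hypothesis below implies
ampleness.

\begin{theorem}\label{hol} \cite[Theorem 3.1.1]{EM}
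Let $\eta$ be a 1-form and $\omega$ a 2-form on a manifold $V$, and
let $A\subset V$ be a compact polyhedron of positive codimension.
There are a diffeomorphism $\Psi$ of $V$, arbitrarily $C^0$-close to
the identity, and a 1-form $\eta'$ near $\Psi(A)$ such that
$(\eta',d\eta')$ is arbitrarily $C^0$-close to $(\eta,\omega)$.
\end{theorem}

\begin{theorem}\label{ci} \cite[Theorem 18.4.1]{EM}
Let $\mathcal R\subset T^*V\oplus\Lambda^2T^*V$ be open. Assume that
for all covectors $\eta,\tau$ and every 2-covector $\omega$ at a
point of $V$, the set of covectors $\nu$ with
$(\eta,\omega+\tau\w\nu)\notin\mathcal R$ is empty or is an affine
subspace of codimension different from one. If $(\eta,\omega)$ is a
section of $\mathcal R$ with $\omega=d\eta$ outside a compact set,
then there is a 1-form $\eta'$, equal to $\eta$ outside a compact
set, such that $(\eta',d\eta')$ is a section of $\mathcal R$.
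\end{theorem}

\section{Main theorem}\label{mainsec}

\begin{theorem}\label{mainth}
Let $X^{2m+1}$ be a closed contact manifold and let $M^{2n}$ have a
strong symplectic fold of convex type. Then $X\x M$ carries a contact
form.
\end{theorem}

{\bf Proof.} Put $Y=X\x M$ and $q=m+n$; we may assume $q\ge1$. Orient
$Y$ by the almost contact structure of Lemma \ref{almost}.

\begin{lemma}\label{soft}
There are a 1-form $\eta$ on $Y$, an open set $\Omega\subset\Int Y$
and a function $F:\Omega\to\R$ such that $\eta\w(d\eta)^q>0$ outside
a compact set $C\subset\Omega$, and $dF\w\eta\w(d\eta)^{q-1}$
vanishes nowhere on $\Omega$.
\end{lemma}

{\bf Proof.} Start with the almost contact structure $(\eta,\omega)$,
extended over an exterior collar if $Y$ has boundary. Triangulate $Y$
so finely that near each top-dimensional simplex there is a function
$F$ with $dF\w\eta$ nowhere zero. Apply Theorem \ref{hol} to the
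$2q$-skeleton $A$, and interpolate between $(\eta',d\eta')$ and
$(\eta,\omega)$ by a cutoff function. If the approximations are close
enough, the new pair, again denoted $(\eta,\omega)$, is almost
contact, and $dF\w\eta\ne0$ holds on each displaced simplex. Moreover
$\omega=d\eta$ near $\Psi(A)$. Identify $Y$ with $\Psi(Y)$ and let
$\Omega$ be the complement of $\Psi(A)$ in it. This is a disjoint
union of open simplices, so the local functions define one function
$F$ on $\Omega$.

A symplectic form in dimension $2q$ has rank $2q-2$ on any
hyperplane. Hence over $\Omega$ our pair is a section of
$$\mathcal R=\{(\eta,\omega):dF\w\eta\w\omega^{q-1}\ne0\}.$$
It remains to check the hypothesis of Theorem \ref{ci}. The map
$$\nu\mapsto dF\w\eta\w(\omega+\tau\w\nu)^{q-1}$$
is affine, with linear part $\nu\mapsto\Xi\w\nu$ for a form $\Xi$ of
degree $2q-1$. A volume form identifies $\Xi$ with a bivector, and
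the linear part with contraction by this bivector. Its rank is
therefore even, and the zero set of the affine map is not a
hyperplane. \bk

{\it A contact form with jumps.} Let
$Q_r=\{|w|,|z|,|x|\le r\}\subset\C^{q-1}\x\R^2$. Apply (\ref{pfaff})
to the levels of $F$, with $F$ as a parameter. Around each point of
$C$ we get coordinates $(w,z,x,F)$ in which $\eta$ restricts on every
level to a positive multiple of $\theta+dz$. Rescaling $x$, and
rescaling $(w,z)$ to $(aw,a^2z)$, we may assume that the chart
contains $Q_4\x J$, where $J$ is a compact interval, and that the
given point lies in $\{0\}\x\Int J$. We choose the sign of $x$ so
that $\eta\w(d\eta)^{q-1}\w dF\w dx>0$.

By compactness there are finitely many such charts, numbered
$j=1,\dots,l$, and functions $b_j\ge0$ supported in the respective
sets $\Int(Q_1\x J)$, such that on all of $Y$
\begin{equation}\label{pos}
\eta\w(d\eta)^q+q\sum_j b_j\,\eta\w(d\eta)^{q-1}\w dF\w dx_j>0.
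\end{equation}
With $\{\cdot\}$ denoting the fractional part, define
\begin{equation}\label{saw}
\eta_R=\eta+\frac1R\sum_{j=1}^l\Bigl\{RF-\frac jl\Bigr\}\,b_j\,dx_j .
\end{equation}
Away from the discontinuities we have, uniformly,
$$\eta_R=\eta+O(1/R),\qquad
d\eta_R=d\eta+dF\w\sum_j b_j\,dx_j+O(1/R).$$
So $\eta_R\w(d\eta_R)^q$ differs from (\ref{pos}) by $O(1/R)$. For
large $R$ the form $\eta_R$ is thus positive contact, and so are its
one-sided limits at the discontinuities. These lie in finitely many
compact sets
$$D=\operatorname{supp}b_j\cap\{F=s\},\qquad Rs-j/l\in\mathbb Z,$$
which we call {\it jumps}. Different jumps have different values of
$s$.

We now put each jump in a normal form. Work in the $j$-th chart near
the level $F=s$, and let $\eta^-$ be the smooth continuation of
formula (\ref{saw}) from the side $F<s$. On the side $F\ge s$ we have
$\eta_R=\eta^--b_j\,dx/R$. On the level itself, $\eta^--\eta$ is a
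combination of the fixed forms $b_1dx_1,\dots,b_ldx_l$ with constant
coefficients in $[0,1/R]$. The Gray--Moser argument on the slice
$x=0$, followed by extension along characteristics, therefore changes
$(w,z)$ by a $C^\infty$-small amount so that (\ref{pfaff}) holds for
$\eta^-$ on this level. The smallness is uniform in $s$. We fix $R$
so large that, for every jump, the new coordinates $(w,z,x)$ cover
$Q_3$ and $D\subset\Int Q_1$.

Next extend $w,z$ off the level along the characteristics of $\eta^-$
in the hypersurfaces $x=\mathrm{const}$. By (\ref{pfaff}) again,
$$\eta^-=G\,(\theta+dz+y\,dx),\qquad G>0,$$
for a function $y$ vanishing on the level. Since $\eta^-$ is contact,
$(w,z,x,y)$ are coordinates on a set $Q_3\x(-\delta,\delta)$.
Changing the signs of both $x$ and $y$ if necessary, we may assume
that $y<0$ is the side $F<s$. For small $\delta$ the sets belonging
to different jumps are disjoint, and on each of them
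\begin{equation}\label{jump}
\eta_R=G\,\bigl(\theta+dz+(y+b)\,dx\bigr).
\end{equation}
Here $b$ is supported in $\Int Q_1\x[0,\delta)$, and its restriction
to $y\ge0$ is smooth and satisfies $1+\p_yb>0$.

It remains to replace (\ref{jump}) by a smooth contact form without
changing it outside a compact subset of $\Int Q_3\x(-\delta,\delta)$.
This takes two lemmas. In the first, $U=(-3,3)^2\x(-\delta,\delta)$
has coordinates $(z,x,y)$, and $S=[-1,1]^2$.

\begin{lemma}\label{torus}
There are a torus $T\subset U\cap\{y\le0\}$ containing $S\x\{0\}$,
closed 1-forms $\mu_0,\mu_1$ on $T$ with $\mu_0\w\mu_1$ nowhere zero,
and a tubular neighborhood $T\x[-\eps,\eps]\subset U$ with normal
coordinate $v$, on which
$$dz+y\,dx=h\,(\mu_0+v\mu_1),\qquad 0<h<2.$$
Near $S\x\{0\}$ we have $h=1$, $v=y$, $\mu_0=dz$ and $\mu_1=dx$.
\end{lemma}

{\bf Proof.} The torus will bound a tube around a transverse knot.
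Put $a=\min(\delta,1)/4$. Let $\Delta\subset[-2,2]\x[-a,a]$ be a
smooth convex disk around $0$ whose boundary contains
$[-\frac32,\frac32]\x\{a\}$. Write points of the plane as
$u=(u_1,u_2)=r\,e(\phi)$, where $e(\phi)$ runs clockwise along
$\p\Delta$ and $\phi$ is the swept area. Then
$\frac12(u_2\,du_1-u_1\,du_2)=r^2d\phi$. For a curve
$(z_0,x_0,y_0)(\tau)$ with $\dot z_0+y_0\dot x_0=1$ put
$$\iota(\tau,u)=\bigl(z_0-y_0u_1-\tfrac12u_1u_2,\ x_0+u_1,\
y_0+u_2\bigr).$$
Substitution gives
$$\iota^*(dz+y\,dx)=P\,d\tau+r^2d\phi,\qquad
P=1+\dot x_0u_2-\dot y_0u_1.$$

Begin with the segment $(\tau,0,-a)$, $|\tau|\le2$. For it $P=1$, and
$\iota$ embeds the solid cylinder $[-2,2]\x\Delta$ in
$U\cap\{y\le0\}$. Close the segment up to a positively transverse
knot in $U\cap\{y<0\}$ which does not meet the cylinder again. This
is possible because an arc that is positively transverse near its
ends has a $C^0$-approximation, unchanged near the ends, that is
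positively transverse everywhere \cite[Section 3.3]{Ge}. Parametrize
the knot as above. Then $\iota$ is an injective immersion along the
union of $[-2,2]\x\Delta$ and the circle $u=0$, so it embeds a
neighborhood of this union.

Choose a function $K(\tau)\in(0,1]$ equal to $1$ on
$[-\frac32,\frac32]$ and to a small constant outside $(-2,2)$. The
equation $r^2=KP$ is quadratic in $r$ and has exactly one positive
root. This root is $\sqrt K$ for $|\tau|\le2$ and is small elsewhere.
The image of its graph under $\iota$ is an embedded torus
$T\subset U\cap\{y\le0\}$, on which $r\le1$ and
$$dz+y\,dx=r^2\mu_0,\qquad\text{where }\ \mu_0=d\tau/K+d\phi.$$
Put $\mu_1=(2/a)\,d\phi$. On the part of $T$ where
$|\tau|,|u_1|\le\frac32$ and $u_2=a$ we have $r=1$, $y=0$,
$z=\tau+ax/2$ and $d\phi=a\,dx/2$. So this part contains $S\x\{0\}$
in its interior, and $\mu_0=dz$, $\mu_1=dx$ on it.

The contact planes are transverse to $T$. Hence there is a Legendrian
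vector field transverse to $T$ and equal to $\p_y$ near $S\x\{0\}$.
Extend $\mu_0,\mu_1$ by projecting to $T$ along its trajectories. The
form $dz+y\,dx$ annihilates this field, so it equals
$h(\mu_0+v\mu_1)$ for functions $h,v$ with $h=r^2$ and $v=0$ on $T$.
The contact condition says that $dv\w\mu_0\w\mu_1\ne0$. Thus $v$ is a
normal coordinate, and any small $\eps$ will do. \bk

\begin{lemma}\label{twist}
Let $E=\{w\in\C^{q-1}:|w|^2\le2\}\x T\x[-\eps,\eps]$. Let $H$ be a
smooth function on $E$ with $H=v$ for $|w|\ge1$ and $\p_vH>0$ near
$v=\pm\eps$. Then $E$ has a contact form equal to
$\theta+\mu_0+H\mu_1$ near $\p E$.
\end{lemma}

{\bf Proof.} Choose a non-decreasing function $\sigma(v)$, equal to
$0$ near $-\eps$ and to $1$ near $\eps$, with $\sigma'>0$ wherever
$\p_vH\le0$. Take $L>2\max|H|$ so large that $\p_v(H+L\sigma)>0$. Let
$\Gamma:\R/L\mathbb Z\to\C$ be a regular convex curve going once
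counterclockwise around $0$, with $\Gamma(s)=1+is$ for
$|s|\le\max|H|$. The form $\mu(\Gamma(s))$ is contact on $T\x\R$, and
$d\theta$ is symplectic. Therefore
\begin{equation}\label{lutz}
\theta+\mu\bigl(\Gamma(H+L\sigma)\bigr)
\end{equation}
is contact on $E$. It equals the given form near $v=\pm\eps$, which
settles the case $q=1$.

For $q\ge2$ we keep (\ref{lutz}) on $|w|\le1$. With $\rho=|w|^{-2}$,
the rest of $E$ becomes $B\x\Pi$, where
$$B=S^{2q-3}\x T,\qquad
\Pi=\{(\rho,v)\}=[\tfrac12,1]\x[-\eps,\eps].$$
We have $\rho\theta=\kappa$. After multiplication by $\rho$, the task
is to find a contact form on $B\x\Pi$ equal to $\kappa+\mu(\Phi)$
near the boundary. Here $\Phi=\rho\,\Gamma(v+L\sigma(v))$ near the
side $\rho=1$ of $\Pi$, and $\Phi=\rho(1+iv)$ near the other three
sides.

The map $\Phi$ is an orientation preserving local diffeomorphism near
$\p\Pi$. It takes $\p\Pi$ to the boundary of the trapezoid
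$\{\rho(1+iv):(\rho,v)\in\Pi\}$, with one full turn along $\Gamma$
inserted. Choose a rational point $c$ inside the trapezoid. It lies
inside $\Gamma$ too. Both curves are convex, so $\arg(\Phi-c)$
increases strictly along $\p\Pi$, by $4\pi$ in total. Consequently
$\zeta=\sqrt{\Phi-c}$ is a single-valued, orientation preserving
local diffeomorphism near $\p\Pi$, and it maps $\p\Pi$ bijectively
onto a curve going counterclockwise around $0$. By the smooth
Schoenflies theorem in the plane, $\zeta$ extends from a neighborhood
of $\p\Pi$ to an embedding $\Pi\to\C$. We use
$\zeta=\zeta_0+i\zeta_1$ as a coordinate on $\Pi$.

Let $\chi(\zeta)$ be supported in $\Int\Pi$ and equal to $1$ near
$\zeta=0$, and take $\varphi:B\to\C$ from Lemma \ref{bour}. We claim
that for suitable constants $\eps_1,\eps_2$ the required form is
\begin{equation}\label{final}
\kappa+\mu\bigl(c+\zeta^2+\eps_1\chi\varphi\bigr)
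+\eps_2\,\chi\,(\zeta_0\,d\zeta_1-\zeta_1\,d\zeta_0).
\end{equation}
It has the right boundary values. The last term is the usual
correction for a contact branched cover, cf.
\cite[Theorem 7.5.4]{Ge}.

Denote by $\beta$ the form (\ref{final}) with $\eps_2=0$. It is the
pullback of the contact form $\kappa+\mu(p)$ on $B\x\C$, $p\in\C$,
under the map which is the identity on $B$ and has
$p=c+\zeta^2+\eps_1\chi\varphi$. Hence $V_0=\beta\w(d\beta)^q$ is a
fixed volume form times the Jacobian of $p$ with respect to $\zeta$.
This Jacobian is $4|\zeta|^2$ where $d\chi=0$, and is positive on the
support of $d\chi$ if $\eps_1>0$ is small. Fix such an $\eps_1$. Then
$V_0\ge0$, with equality exactly on $B\x\{0\}$.

For general $\eps_2$ the corresponding top degree form is
$V_0+\eps_2V_1+O(\eps_2^2)$, and along $B\x\{0\}$
$$V_1=2q\,\beta\w(d\beta)^{q-1}\w d\zeta_0\w d\zeta_1.$$
This vanishes nowhere, because $\beta$ restricts on $B\x\{0\}$ to the
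contact form of Lemma \ref{bour}. As $B$ is connected, we can choose
the sign of $\eps_2$ so that $\eps_2V_1>0$ on a compact neighborhood
of $B\x\{0\}$. Outside that neighborhood $V_0$ has a positive lower
bound. So (\ref{final}) is contact for small $\eps_2$ of this sign.
\bk

We return to (\ref{jump}) and take $T$ from Lemma \ref{torus}. Since
$T\subset\{y\le0\}$, for small $\eps$ the set $T\x[-\eps,\eps]$ meets
$S\x[0,\delta)$ only where $h=1$, $v=y$ and $\mu_1=dx$. Substitute
$w=\sqrt h\,w'$, so that $\theta=h\theta'$, and form the set $E$ of
Lemma \ref{twist} with the variable $w'$. On $E$ we have $|w|<2$, so
$E$ lies in our chart. It contains the jump in its interior, and on
it
$$\eta_R=Gh\,\bigl(\theta'+\mu_0+(v+b)\mu_1\bigr).$$
Multiply $b$ by a function of $v$ equal to $0$ for $v\le\eps/3$ and
to $1$ for $v\ge2\eps/3$. This changes nothing near $\p E$, and it
turns $v+b$ into a smooth function $H$ as in Lemma \ref{twist}.
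Replace $\eta_R$ on $E$ by $Gh$ times the contact form given by that
lemma. Doing so at every jump, we obtain a smooth contact form on
$Y$. This proves Theorem \ref{mainth}. \bk

\section{Concluding remarks}\label{finalsec}

The product structure entered only through Lemma \ref{almost}. Thus
the same argument shows that every compact almost contact manifold
carries a contact form, a fact first proved in \cite{BEM}. That paper
also controls the homotopy class and classifies overtwisted
structures. We claim neither.

We end with the reason why the route of \cite{HW} was not followed;
nothing above depends on it. The confoliation $\tilde\eta$ of that
paper satisfies $\tilde\eta\w(d\tilde\eta)^{q-1}=0$ along its
singular set $\Sigma$. As noted there, this makes the points of
$\Sigma$ inaccessible in the sense of \cite{AW}. The proposed remedy
is to multiply by a positive function $k$. However,
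$$k\tilde\eta\w\bigl(d(k\tilde\eta)\bigr)^{q-1}
=k^q\,\tilde\eta\w(d\tilde\eta)^{q-1},$$
so these points remain inaccessible. (The product computed in
\cite[Lemma 3.5]{HW} contains the 1-form $2\nu+\lambda$ twice and is
zero.)

No other small perturbation can work when $m=n=1$. In the notation of
\cite{HW}, near $\Sigma$ the form $\tilde\eta/h_1$ is
$\nu+u\lambda+\sigma$, where $u=f(t)/h_1(r)$ and $\sigma$ is a 1-form
on $D^2\x[-1,1]$. Off $\Sigma$ the contact condition reads
$du\w d\sigma\ne0$. There the contact bundle is the symplectic sum of
a trivial plane bundle and of $\ker du\subset T(D^2\x[-1,1])$. The
gradient of $u$ has an isolated zero of index $-1$ at the origin.
Hence the first Chern class takes the value $\pm2$ on a small
2-sphere linking $\Sigma$. A contact form $C^1$-close to $\tilde\eta$
would give the same value, which is impossible because this sphere
bounds a ball.

\begin{thebibliography}{BEM}

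\bibitem[AW]{AW} S. J. Altschuler, L. F. Wu, {\it On deforming
confoliations}, J. Differential Geom. 54 (2000), 75--97.

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg, E. Murphy, {\it
Existence and classification of overtwisted contact structures in all
dimensions}, Acta Math. 215 (2015), 281--361.

\bibitem[Bo]{Bo} F. Bourgeois, {\it Odd dimensional tori are contact
manifolds}, Int. Math. Res. Not. 2002, no. 30, 1571--1574.

\bibitem[BCS]{BCS} J. Bowden, D. Crowley, A. I. Stipsicz, {\it
Contact structures on $M\x S^2$}, Math. Ann. 358 (2014), 351--359.

\bibitem[EM]{EM} Y. Eliashberg, N. Mishachev, {\it Introduction to
the h-principle}, Graduate Studies in Mathematics 48, Amer. Math.
Soc., 2002.

\bibitem[EP]{EP} J. B. Etnyre, D. M. Pancholi, {\it On generalizing
Lutz twists}, J. London Math. Soc. 84 (2011), 670--688; erratum
appended to arXiv:0903.0295.

\bibitem[Ge]{Ge} H. Geiges, {\it An introduction to contact
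topology}, Cambridge University Press, 2008.

\bibitem[GS]{GS} H. Geiges, A. I. Stipsicz, {\it Contact structures
on product five-manifolds and fibre sums along circles}, Math. Ann.
348 (2010), 195--210.

\bibitem[Gi]{Gi} E. Giroux, {\it G\'eom\'etrie de contact: de la
dimension trois vers les dimensions sup\'erieures}, Proceedings of
the ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem[Gr]{Gr} M. Gromov, {\it Partial differential relations},
Springer, 1986.

\bibitem[HW]{HW} B. Hajduk, R. Walczak, {\it Constructions of contact
forms on products and piecewise fibered manifolds}, arXiv:1204.1692.

\bibitem[Lu]{Lu} R. Lutz, {\it Sur la g\'eom\'etrie des structures de
contact invariantes}, Ann. Inst. Fourier 29 (1979), 283--306.

\bibitem[McD]{McD} D. McDuff, {\it Applications of convex integration
to symplectic and contact geometry}, Ann. Inst. Fourier 37 (1987),
107--133.

\end{thebibliography}

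\end{document}
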